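\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newtheorem{nota}[defi]{Remark}
\newtheorem{exa}[defi]{Example}
\theoremstyle{plain}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prp}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{coro}[defi]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\DT}{\mathsf{DT}}
\newcommand{\Hilb}{\mathsf{Hilb}}
\newcommand{\sw}{\mathsf w}
\newcommand{\sv}{\mathsf v}
\newcommand{\sA}{\mathsf A}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
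\newcommand{\im}{\operatorname{im}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\SL}{\mathrm{SL}}

\title[Donaldson-Thomas invariants of {$[\C^4/G]$}]{K-theoretic Donaldson-Thomas invariants of $[\C^4/G]$\\ and a five-term relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every finite abelian group $G\subset\SL_4(\C)$, with no restriction on ages, we compute the K-theoretic zero-dimensional Donaldson-Thomas invariants of $[\C^4/G]$ in all classes $R$ with $\chi(R,R)\le0$. They vanish outside the radical of the Euler form. On the radical, their generating series is a product of four factors, one for each coordinate axis, each depending on a single torus weight. The proof rests on a five-term relation for the fourfold vertex, obtained from a residue theorem on Hilbert schemes of a quantum Calabi-Yau $5$-fold.
\end{abstract}

\maketitle

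\section{Introduction}

\subsection{Background}
Nekrasov's Magnificent Four formula \cite{Nek,NP} evaluates a weighted count of solid partitions. Kool-Rennemo \cite{KR} identified this count with the K-theoretic $\DT_4$-invariants of $\Hilb^n(\C^4)$ in the sense of Oh-Thomas \cite{OT}, and proved the formula. Other proofs have since been given in \cite{Liu26,Cao}.

Cao-Kool-Monavari \cite{CKM23} set up the vertex of $[\C^4/G]$ for any finite abelian $G\subset\SL_4(\C)$; see also \cite{BFTZ,ST}. They conjectured closed formulas when all elements have age at most one, that is, for $\Z_r\subset\SL_2$ and $\Z_2\times\Z_2\subset\mathrm{SO}_3$. For $\Z_r$, Liu \cite{Liu25} proved the cohomological formula and Thimm \cite{Thi} proved the K-theoretic threefold specialization.

These groups fix a line, so their Euler form is zero. For a general $G$ the Euler form is indefinite, and a crepant resolution either does not exist or contracts more than curves. We know of no formula in the literature for such groups, even a conjectural one. This paper treats all finite abelian $G$ at once.

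\subsection{$\DT_4$-invariants of $[\C^4/G]$}
Let $G\subset\SL_4(\C)$ be finite and diagonal. Write its character group $\Gamma$ additively, and let $\rho_i\in\Gamma$ be the character of $x_i$. A representation $R$ is a vector $(R_\gamma)_{\gamma\in\Gamma}$, and $q^R=\prod q_\gamma^{R_\gamma}$. For $S\subset[4]=\{1,2,3,4\}$ put $\rho_S=\sum_{i\in S}\rho_i$ and $h_S(M,N)=\sum_\gamma M_\gamma N_{\gamma+\rho_S}$. Define
\[
\chi(M,N)=\sum_{S\subset[4]}(-1)^{|S|}h_S(M,N),\qquad
\langle M,N\rangle_a=\sum_{S\subset[4]\setminus a}(-1)^{|S|}h_S(M,N).
\]
The first form is the Euler form of $[\C^4/G]$. Let $G_a=\ker\rho_a$ be the pointwise stabilizer of the $a$-th axis and $m_a=|G/G_a|$. The representations $\Ind_aR'$ induced from $G_a$ are the vectors invariant under translation by $\rho_a$. They lie in the radical of $\chi$.

The Calabi-Yau torus $\T$ has characters $t_i$ with $t_1t_2t_3t_4=1$. A monomial $t^\alpha$ has colour $\rho(\alpha)=\sum\alpha_i\rho_i$, and $(-)^G$ denotes the part of colour $0$. Put $[x]=x^{1/2}-x^{-1/2}$, extended multiplicatively to virtual characters.

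\begin{defi}\label{def-DT}
For a solid partition $\pi\subset\Z_{\ge0}^4$, let $R=R(\pi)$ count its boxes by colour. Put $Z_\pi=\sum_{\alpha\in\pi}t^\alpha$ and
\begin{gather*}
\sv_\pi=\Big(Z_\pi-Z_\pi\overline{Z_\pi}\prod_{i=1}^3(1-t_i^{-1})\Big)^G,\qquad
\mu_\pi=|\{(i,i,i,j)\in\pi:j>i\}|,\\
\ell_\pi=\prod_{\alpha\in\pi}(t^{\alpha})^{\chi(\rho(\alpha),R)/2},\qquad
\sw_\pi=(-1)^{\mu_\pi}\,\ell_\pi\,[-\sv_\pi]\prod_{\alpha\in\pi,\ \rho(\alpha)=0}t^{-\alpha/2}(y-t^\alpha).
\end{gather*}
The \emph{$\DT_4$-series} of $[\C^4/G]$ is $\DT_G(t,y;q)=\sum_\pi\sw_\pi q^{R(\pi)}$. We write $\DT_G^{\le0}$ for the sum of its terms with $\chi(R,R)\le0$.
\end{defi}

Up to rescaling $q_0$ by $\pm y^{1/2}$, this is the vertex of \cite{CKM23}, twisted by $\ell_\pi$. The twist is the fibre of a product of tautological determinants. It is trivial on the radical of $\chi$, hence for every group in the conjectures of \cite{CKM23}, and it disappears in the cohomological limit. The condition $\chi(R,R)\le0$ says that the virtual dimension $R_0-\frac12\chi(R,R)$ is at least the rank $R_0$ of the insertion.

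We use square roots of the $t_i$ with product $1$, and put
\[
\tau_i=t_i^{1/2}\quad(i\le3),\qquad \tau_4=-t_4^{1/2}.
\]
In the variables $\tau_i$ the weights are symmetric in the four directions. If $\rho_a=0$, the only square root they involve is $\tau_a$ (Corollary \ref{cor-sym}).

\subsection{Main results}
Choose auxiliary variables $\kappa_{ab}$, $a,b\in[4]$, subject only to $\kappa_{aa}=1$, $\kappa_{ab}\kappa_{ba}=1$ and $\prod_b\kappa_{ab}=t_a$. Define
\[
t^{(a)}_a=t_a^{m_a},\qquad t^{(a)}_b=\kappa_{ba}^{m_a}\quad(b\ne a),\qquad \sZ_a=\DT_{G_a}(t^{(a)},y;q),
\]
where $\sZ_a$ is evaluated with the square root $\tau_a^{m_a}$. Series for $G_a$ act on series for $G$ by
\begin{equation}\label{eq-action}
q^{R'}\circ_aq^N=\tau_a^{\langle\Ind_aR',N\rangle_a}\,q^{\Ind_aR'+N}.
\end{equation}
We abbreviate $\sZ\circ_a1$ to $\Ind_a\sZ$.

\begin{mthm}[\S\ref{sec-proofs}]\label{thmA}
For every finite diagonal $G\subset\SL_4(\C)$,
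\[
\DT_G=\sZ_1\circ_1\sZ_2\circ_2\sZ_3\circ_3\sZ_4\circ_4\Big(1+\sum_{\chi(R,R)>0}\mathsf P_R\,q^R\Big),
\]
where $\mathsf P_R$ is a polynomial in $y$ of degree at most $\frac12\chi(R,R)$ which vanishes at $y=1$. In particular,
\[
\DT_G^{\le0}=\prod_{a=1}^4\Ind_a\sZ_a .
\]
Hence the invariant of a class with $\chi(R,R)\le0$ is zero unless $R$ is a sum of representations induced from the $G_a$.
\end{mthm}

For $G=\Z_4$ acting by scalars and $\kappa_{ab}=(t_a/t_b)^{1/4}$, the $t^{(a)}$ are the weights at the four fixed points of $K_{\mathbb P^3}$. So Theorem \ref{thmA} is a crepant resolution formula, and it holds whether or not a resolution exists.

The four factors can be computed from plane partitions. Let $G'\subset\SL_3(\C)$ be finite and diagonal. Give its series the quantum torus product
\[
q^M*q^N=\tau^{\langle M,N\rangle}q^{M+N},\qquad \langle M,N\rangle=\sum_{S\subset\{1,2,3\}}(-1)^{|S|}h_S(M,N).
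\]
Fix a very general $\sigma\in\mathbb R^3$ with sum zero. For a plane partition $\lambda$, let $T_\lambda$ be the Zariski tangent space of $\Hilb([\C^3/G'])$ at $\lambda$. Let $\mathrm{ind}_\sigma\lambda$ be the number of $\sigma$-negative weights of $T_\lambda$ minus the number of $\sigma$-positive ones. Put
\[
\mathsf D=\sum_\lambda(-\tau)^{R(\lambda)_0}\,\tau^{\mathrm{ind}_\sigma\lambda}q^{R(\lambda)}.
\]
There is a unique $\sA\in1+q_0\mathbb Q(\tau)[[q]]$ with $\sA=\sA(\tau^2q_0)*\mathsf D$, where only $q_0$ is rescaled. Define $\mathsf E_{G'}^\sigma(\tau,y)=\sA(yq_0)^{-1}*\sA$.

\begin{mthm}[\S\ref{sec-proofs}]\label{thmB}
Let $(\sigma_{ab})$ be a very general real skew-symmetric $4\times4$ matrix with zero row sums, and put $\sigma^{(a)}=(\sigma_{ba})_{b\ne a}$. Regard $G_a$ as a subgroup of $\SL_3(\C)$. Then
\[
\DT_G^{\le0}=\prod_{a=1}^4\Ind_a\mathsf E_{G_a}^{\sigma^{(a)}}(\tau_a^{m_a},y).
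\]
\end{mthm}

The formula becomes a plethystic exponential when $\C^4/G$ has only transverse $A$-singularities away from the origin. In that case each $G_a$ is a cyclic subgroup of some $\SL_2$, of order $r_a\ge1$. Let $\varrho$ be the character by which it acts on one of the two coordinates that it moves. Put $q_{a,[i,j]}=q^{\Ind_a(\varrho^i\oplus\dots\oplus\varrho^j)}$ and
\[
\Phi_a=r_a+\sum_{0<i\le j<r_a}\big(q_{a,[i,j]}+q_{a,[i,j]}^{-1}\big),\qquad
Q=\prod_\gamma q_\gamma,\qquad \varphi(t)=\frac{1+t}{2(1-t)}.
\]

\begin{mthm}[\S\ref{sec-proofs}]\label{thmC}
If each $G_a$ fixes at least two coordinates, then
\[
\DT_G^{\le0}\big|_{q_0\to-q_0}=\Exp\Big(\sum_{a=1}^4\varphi(t_a^{m_a})\,\Phi_a\cdot\sum_{n\ge1}(1-y^n)Q^n\Big).
\]
This applies, with $\Phi_a=1$ and $m_a=|G|$, to every $G$ acting freely on $\C^4\setminus0$. For such $G$, the series $\DT_G^{\le0}$ equals the zero-dimensional vertex series of any toric crepant resolution of $\C^4/G$.
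\end{mthm}

One has $\sum_a\varphi(t_a)=[t_1t_2][t_1t_3][t_2t_3]/([t_1][t_2][t_3][t_4])$, so the case $G=1$ is the Magnificent Four formula. The case $\Z_r\subset\SL_2$ is \cite[Conj.~5.13]{CKM23}, and its cohomological limit is the main theorem of \cite{Liu25}.

\subsection{The five-term relation}
We adjoin a fifth coordinate with $x_5x_a=t_ax_ax_5$. The resulting algebra is not Calabi-Yau, but it becomes so if we also impose $x_ax_b=\kappa_{ab}x_bx_a$. Its finite-dimensional modules are supported on the five coordinate axes.

We consider modules generated by a vector $v$ with $(\sum_ix_i^{m_i}-w)v=0$. Their moduli space is proper over the $w$-line, and the Calabi-Yau condition provides a residue on it. For $w\neq0$ the residue is a product of five fourfold vertices. It is also regular at $w=0$, and homogeneous of degree $\frac12\chi(R,R)$ in $(w,y)$. For $G=1$ the outcome is
\begin{equation}\label{eq-five}
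\prod_{a=1}^5\DT_{1}\big((\kappa_{aj})_{j\ne a},y;q\big)=1
\end{equation}
for a multiplicatively skew-symmetric $5\times5$ matrix $(\kappa_{ij})$ whose rows have product $1$. The general statement is Theorem \ref{thm-five}.

\subsection{Related works and open cases}
The sign computation in \S\ref{sec-one} reduces to a lemma of Kool-Rennemo \cite{KR}, whose use for orbifolds follows \cite{Liu25}. The residue is a variant of the virtual residue of Chang-Li \cite{CL}. The $2$-form \eqref{eq-omega} comes from the superpotential of a quantum affine space (cf.\ \cite{BSW}), and has the shape of the $(-3)$-shifted Darboux form of \cite{BBJ}; no derived geometry is used. The limit in Theorem \ref{thmB} is that of Nekrasov-Okounkov \cite{NO}. Quotients like $\sA(yq_0)^{-1}*\sA$ are familiar from framed motivic invariants \cite{Moz}.

We do not determine $\mathsf P_R$ for $\chi(R,R)>0$. These terms do occur: for $\Z_4$ acting by scalars and $R$ the trivial character, $\chi(R,R)=2$ and $\mathsf P_R=y-1$. Non-abelian groups are not treated.

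\subsection*{Conventions and Notations}
We work over $\C$. A subscript $S$ on $t,z,\theta$ denotes the product over $S$, and $h_S=h_S(R,R)$. A bar inverts the $t_i$. The operator $\Exp$ is the plethystic exponential in all variables.

\section{Recollection of the fourfold vertex and of residues}

\subsection{The fourfold vertex}
We need two known facts. Let $\mathcal O_\pi$ be the structure sheaf of the subscheme of $\C^4$ given by $\pi$.

\begin{lem}\label{lem-known}
\begin{enumerate}
\item \textup{(\cite[Lem.~2.1]{CK20}, \cite[\S1]{CKM22})} The tangent space of $\Hilb(\C^4)$ at $\pi$ has no $\T$-fixed part, and $\sv_\pi$ has no $\T$-fixed term.
\item \textup{(\cite[Lem.~4.6]{KR})} Regarding $\mathcal O_\pi$ as a $\C[x_1,x_2,x_3]$-module, we have $\Ext^2(\mathcal O_\pi,\mathcal O_\pi)^\T=0$ and $\dim\Ext^3(\mathcal O_\pi,\mathcal O_\pi)^\T=\mu_\pi$.
\end{enumerate}
\end{lem}

These facts are stated in the references for $G=1$. A $\T$-fixed term always has colour $0$, so the fixed parts are the same for every $G$. For the same reason, the computation in \cite[\S4.3]{Liu25} shows that $(-1)^{\mu_\pi}[-\sv_\pi]$ is the Oh-Thomas localization weight, up to a sign depending only on $R$. Below we use only Definition \ref{def-DT}.

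Let $\sw_\pi[c,y]$ and $\DT_G[c,y]$ be obtained by replacing $y-t^\alpha$ with $y-ct^\alpha$. Every non-empty $\pi$ contains the origin, so $\DT_G[c,c]=1$.

For $b\in[4]$, let $\sw^b_\pi[c,y]$ be the same weight with $b$ playing the role of the fourth direction. It is a function of square roots of the three $t_j$ with $j\ne b$. Call $(S,\alpha,\beta)$ \emph{admissible} if $S\subset[4]\setminus b$, $\alpha,\beta\in\pi$ and $\rho(\alpha)-\rho(\beta)=\rho_S$. Then
\begin{equation}\label{eq-ell}
\sv^b_\pi=Z_\pi^G-\sum_{\rm adm.}(-1)^{|S|}\,t^{\alpha-\beta}/t_S,\qquad
\ell_\pi=\prod_{\rm adm.}\big(t^{(\alpha+\beta)/2}\big)^{(-1)^{|S|}}.
\end{equation}
The second formula follows by pairing each subset of $[4]$ with its complement in the definition of $\chi$. Consequently
\begin{equation}\label{eq-parity}
\sw^b_\pi\in\prod_{S\subset[4]\setminus b}t_S^{h_S/2}\cdot\mathbb Q(t)[c,y].
\end{equation}

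\subsection{Pfaffians}
A \emph{Pfaffian complex} is an exact sequence of vector spaces
\[
0\to C^0\xrightarrow{d_0}C^1\xrightarrow{d_1}C^2
\]
with $\dim\operatorname{coker}d_1=2k$, together with $\omega\in\Lambda^2(C^2)^*$ whose kernel contains $\im d_1$. Choose $\beta:C^0\oplus C^2\to C^1$ with $\beta|_{C^0}=d_0$ and $\beta d_1\equiv\id$ modulo $\im d_0$. Define
\[
\Pf(C):\det(C^1)^*\to\det(C^0\oplus C^2)^*,\qquad \mathrm{vol}\mapsto\beta^*\mathrm{vol}\wedge\omega^k/k!.
\]
Two choices of $\beta$ differ by a map from $C^2$ into $\im d_0$ and a map factoring through $\operatorname{coker}d_1$. Neither changes the result.

\begin{lem}\label{lem-mult}
Let $C=C'\oplus C''$ as graded spaces, with $C'$ a subcomplex and $\omega=\omega'+\omega''$. If $C'$ and $C''=C/C'$ are Pfaffian complexes, then so is $C$, and $\Pf(C)=\Pf(C')\otimes\Pf(C'')$.
\end{lem}
\begin{proof}
Choose $\beta$ triangular, with diagonal entries $\beta',\beta''$. The off-diagonal entry contributes only linear forms on $C''$. These are killed by the top form $\beta''^*\mathrm{vol}\wedge\omega''^{k''}$.
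\end{proof}

\subsection{Residues}
\begin{lem}\label{lem-res}
Let $Y$ be smooth and quasi-projective of dimension $d$. Let $F$ be a bundle of rank $n$ on $Y$, with an isomorphism $K_Y\cong\det F^*$. On $Y\times\mathbb A^r$, let $s$ be a section of $F$ whose zero scheme $\mathcal Z$ is proper over $\mathbb A^r$, and let $\Omega$ be a section of $\Lambda^{n-d}F^*$ with $\iota_s\Omega=0$. Then there is a polynomial $\operatorname{Res}\Omega$ on $\mathbb A^r$ with the following property.

At a point of $\mathbb A^r$ where the fibre of $\mathcal Z$ is finite and reduced, $\operatorname{Res}\Omega$ is the sum over that fibre of the values
\[
\Omega\in\det(F/T_Y)^*\cong\det F^*\otimes K_Y^{-1}\cong\C .
\]
\end{lem}
\begin{proof}
The Koszul complex $\mathcal K=(\Lambda^{-\bullet}F^*,\iota_s)$ is exact off $\mathcal Z$, and it projects onto its leftmost term $\det F^*[n]$. So $\Omega$ defines a class in $H^{d-n}(\mathcal K)=H^{d-n}_{\mathcal Z}(\mathcal K)$, and hence one in $H^d_{\mathcal Z}(Y\times\mathbb A^r,K_Y)$. Take a smooth compactification $\overline Y$. By properness $\mathcal Z$ is closed in $\overline Y\times\mathbb A^r$. We may therefore map the class to $H^d(\overline Y,K_{\overline Y})\otimes\mathcal O(\mathbb A^r)$ and take its trace. This construction commutes with restriction to points of $\mathbb A^r$.

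Near a reduced zero, there are local coordinates and a frame with $s=(y_1,\dots,y_d,0,\dots,0)$. The class is then the Grothendieck symbol of $g\,dy/(y_1\cdots y_d)$, where $g$ is the coefficient of $\Omega$ along the last $n-d$ frame vectors. Its trace is $g(0)$, up to a sign depending only on $n$ and $d$, which we absorb into the definition.
\end{proof}

\section{Hilbert schemes of points on a quantum Calabi-Yau $5$-fold}

\subsection{The moduli spaces}
Put $\rho_5=0$, $m_5=1$ and $G_5=G$. Consider the torus of matrices $(p_{ij})_{i,j\in[5]}$ with
\[
p_{ii}=1,\qquad p_{ij}p_{ji}=1,\qquad \prod_jp_{ij}=1.
\]
The $p_{ij}$ with $i<j\le4$ are coordinates on it. Fix a very general point. Put $\kappa_{ij}=p_{ij}^2$, $t_a=\kappa_{5a}$ and $t_a^{1/2}=p_{5a}$. This agrees with the notation of Theorem \ref{thmA}. Define the $\Gamma$-graded algebra
\[
\mathcal A=\C\langle x_1,\dots,x_5\rangle/(r_{ij}),\qquad r_{ij}=p_{ij}^{-1}x_ix_j-p_{ij}x_jx_i,
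\]
and write $u_i=x_i^{m_i}$.

Let $V$ be a $\Gamma$-graded space of dimension vector $R$. For $S\subset[5]$ let $H_S$ be the space of endomorphisms of degree $\rho_S$. It has dimension $h_S$, and the trace makes it dual to $H_{[5]\setminus S}$. Put
\[
C^0=H_\emptyset,\qquad C^1=\bigoplus_iH_i\oplus V_0,\qquad C^2=\bigoplus_{i<j}H_{ij}\oplus V_0 .
\]
Let $Y_R$ be the quotient by $\prod\mathrm{GL}(V_\gamma)$ of the set of $(x,v)\in C^1$ such that $v$ generates $V$ under the $x_i$. This non-commutative Hilbert scheme is smooth, and it is projective over the affine quotient of $\bigoplus H_i$. The representation $C^2$ defines a bundle $F$ on $Y_R$, with section
\[
s=\big((r_{ij})_{i<j},\,fv\big),\qquad f=\sum_{i=1}^5e_iu_i-w,
\]
depending on parameters $e_i$ and $w$. We have $\operatorname{rk}F-\dim Y_R=2k$, where $k=h_{12}+h_{13}+h_{23}$.

Let $\xi_{ij}=-\xi_{ji}$ be the matrix of linear coordinates on $H_{ij}$, regarded as anticommuting variables. Let $\epsilon$ denote the sign of a permutation. Define
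\begin{equation}\label{eq-omega}
\omega=\frac14\sum_{(i,j,l,m,n)}\epsilon(i,j,l,m,n)\,p_{ij}^{-1}p_{il}^{-1}\tr(x_i\,\xi_{jl}\,\xi_{mn})\in\Gamma(Y_R,\Lambda^2F^*).
\end{equation}

\begin{lem}
We have $\iota_s\omega=0$.
\end{lem}
\begin{proof}
Contracting the first $\xi$ gives $\frac12\sum\epsilon\,p_{ij}^{-1}p_{il}^{-1}p_{jl}^{-1}\tr(x_ix_jx_l\xi_{mn})$. Contracting the second, and relabelling by an even permutation, gives $-\frac12\sum\epsilon\,p_{lm}^{-1}p_{ln}^{-1}p_{ij}^{-1}\tr(x_l\xi_{mn}x_ix_j)$. These cancel because $p_{lm}p_{ln}=p_{il}p_{jl}$.
\end{proof}

At a zero of $s$ we obtain a complex $C$, with $d_0g=(([x_i,g])_i,-gv)$ and $d_1=ds$. Differentiating $\iota_s\omega=0$ shows that $\omega$ kills $\im d_1$. Thus $C$ is a Pfaffian complex exactly when the zero is isolated and reduced.

\subsection{Trivializations of the determinant}
Fix $a\ne b$ in $[5]$ and put $B=[5]\setminus\{a,b\}$. For a two-element set $S\subset[5]\setminus a$, let $S'$ be its complement in $[5]\setminus a$ and put $\epsilon_S=\epsilon(a,S,S')$.

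Suppose we are given isomorphisms $J_S:H_S\to H_{S\cup a}$ for $S\subset B$. Put $J_b=-J_B^{\,t}:H_b\to H_{ab}$. The \emph{model} attached to $J$ is the Pfaffian complex on the spaces $C^\bullet$ with
\[
d_0=J_\emptyset,\qquad d_1=\bigoplus_{j\ne a}J_j\oplus\id_{V_0},\qquad
\omega=\sum_{S\subset B,\,|S|=2}\epsilon_S\tr\big(J_S(\xi_S)\,\xi_{S'}\big).
\]
Here $H_{aj}$ has coordinates $\xi_{aj}$, and $d_1$ vanishes on $H_a$. Write $\nu_{a,b}(J)$ for its Pfaffian. Since $H_{S\cup5}=H_S$, we can define
\[
\nu_b=\nu_{5,b}(\id),\qquad\nu=\nu_4 .
\]
The map $\nu$ is gauge equivariant, so it gives an isomorphism $K_{Y_R}\cong\det F^*$.

These definitions and the next lemma also apply to a \emph{block}. By this we mean a collection of summands of the $H_S$ and of $V_0$ which is self-dual under the trace and preserved by the maps involved. Models are direct sums over blocks.

\begin{lem}\label{lem-model}
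\begin{enumerate}
\item $\nu_{a,b}(J')/\nu_{a,b}(J)=\prod_{S\subset B}\det(J_S^{-1}J'_S)^{(-1)^{|S|}}$.
\item Let $C$ be a complex on the spaces $C^\bullet$, with a form $\omega$ killing $\im d_1$. Assume that the following agree with the model:
\begin{itemize}
\item the component $C^0\to H_a$ of $d_0$;
\item the component $\bigoplus_{j\ne a}H_j\oplus V_0\to\bigoplus_jH_{aj}\oplus V_0$ of $d_1$, except that $\id_{V_0}$ may be replaced by an automorphism $\Delta$;
\item the restriction of $\omega$ to $\bigoplus_{S\not\ni a}H_S$.
\end{itemize}
Then $C$ is a Pfaffian complex, and $\Pf(C)=\nu_{a,b}(J)/\det\Delta$.
\item For $b\le3$ we have $\nu_b=(-1)^{\eta_b}\nu$, where $\eta_b=\sum_{b\in S\subset\{1,2,3\}}h_S$.
\item If $a,b\le4$ and $J_{S\cup5}=J_S$ for all $S\subset B\setminus5$, then $\nu_{a,b}(J)=\nu_b$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is immediate from the definition.

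In (2), exactness follows from the invertibility of the two components. Take $\beta$ to be the inverse of the second component on $\bigoplus H_{aj}\oplus V_0$, and zero on the rest of $C^2$. Then $\beta^*\mathrm{vol}$ is a top form on $C^0\oplus\bigoplus H_{aj}\oplus V_0$. So only the stated restriction of $\omega$ contributes.

In (3), write $\{1,2,3\}=\{b,c,d\}$. The two models differ by the sign of $d_1$ on $H_b$ and $H_4$, and by the signs of the terms $\tr(\xi_{bc}\xi_{d4})$ and $\tr(\xi_{bd}\xi_{c4})$. Since $h_4=h_{123}$, the claim follows.

In (4), write $[4]=\{a,b,c,d\}$. Add the differentials and the forms of the two models, keeping a single copy of $\id_{V_0}$. We have $d_1d_0=0$, because the two contributions to $\xi_{a5}=-\xi_{5a}$ cancel. The image of $\phi\in H_c$ is $(\xi_{ac},\xi_{5c})=(J_c\phi,\phi)$. It is killed by
\[
\epsilon(a,5,c,d,b)\big(\tr(J_c(\xi_{5c})\xi_{db})-\tr(\xi_{ac}\xi_{db})\big),
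\]
and the same argument applies to $H_d$. The image of $\phi\in H_b$ is $(\xi_{ab},\xi_{5b})=(-J_{cd}^{\,t}\phi,-\phi)$. It is killed by
\[
\epsilon(a,c,d,5,b)\big(\tr(J_{cd}(\xi_{cd})\xi_{5b})-\tr(\xi_{cd}\xi_{ab})\big).
\]
The form does not involve $\xi_{a5}$. Hence (2) applies to the sum in both directions $a$ and $5$, and the two Pfaffians agree.
\end{proof}

At a zero of $s$, put $z_j=p_{aj}$ and
\[
D_S\phi=z_S^{-1}x_a\phi-z_S\,\phi x_a\qquad(S\subset[5]\setminus a).
\]
The components $C^0\to H_a$ and $H_j\to H_{aj}$ of the differentials are $D_\emptyset$ and $D_j$, and $D_b=-D_B^{\,t}$. By \eqref{eq-omega}, the restriction of $\omega$ to $\bigoplus_{S\not\ni a}H_S$ is the model form for $J=D$. So Lemma \ref{lem-model}(2) applies to any block on which the $D_S$ are invertible.

\subsection{Properness and homogeneity}
\begin{lem}\label{lem-proper}
At a zero of $s$, the module $V$ splits canonically as $V^0\oplus V^1\oplus\dots\oplus V^5$. Here $x_a$ is invertible on $V^a$ and nilpotent on the other summands. If $w\ne0$, then $V^0=0$. If $e_a=1$, the eigenvalues of $u_a$ on $V^a$ are $w$ times elements of a finite set depending only on $R$ and $p$. Moreover:
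\begin{enumerate}
\item for $e_1=\dots=e_5=1$, the zero scheme of $s$ is proper over the $w$-line;
\item for $e_a=w=1$, the part of the zero scheme where $x_a$ is invertible is proper over the space of $(e_j)_{j\ne a}$.
\end{enumerate}
\end{lem}
\begin{proof}
Each $x_a$ is normal in $\mathcal A$, so its generalized kernel and its stable image are submodules. Where $x_a$ is invertible, $x_j$ multiplies its eigenvalues by $\kappa_{aj}$. This is not a root of unity, so $x_j$ is nilpotent there. This gives the splitting.

If $w\ne0$, then $f$ is invertible on $V^0$. So the component of $v$ in $V^0$ is zero, and $V^0=0$.

The ideal $(x_j:j\ne a)$ acts nilpotently on $V^a$. On the quotient of $V^a$ by this ideal, $u_a$ acts as $w$. On the graded pieces of the filtration by its powers, the eigenvalues are therefore $w\prod_j\kappa_{aj}^{m_a\alpha_j}$ with $|\alpha|<\dim V$.

Monomials containing two different variables have trace zero. Hence all invariants of $x$ are bounded when $w$ is bounded, and (1) follows since $Y_R$ is projective over the affine quotient. In (2), $\det u_a$ takes finitely many non-zero values. So the locus is closed, and the same argument applies.
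\end{proof}

\begin{lem}\label{lem-scale}
Consider $\Pf(C)/\nu$ at a reduced isolated zero. It is unchanged by $(x_j,e_j)\mapsto(\lambda x_j,\lambda^{-m_j}e_j)$ for $j\le4$. For $j=5$, this substitution multiplies it by $\lambda^{\chi(R,R)/2}$. Multiplying $f$ by $\lambda$ multiplies it by $\lambda^{-R_0}$.
\end{lem}
\begin{proof}
The old and new complexes are identified by scaling $H_j$ and all $H_{ij}$ by $\lambda$, and this multiplies $\omega$ by $\lambda$. So the exponent is $k+h_j-\sum_{i\ne j}h_{ij}$. It equals $0$ for $j\le4$. For $j=5$ it equals $h_\emptyset-\sum_{i\le4}h_i+k=\frac12\chi(R,R)$. The last claim is clear.
\end{proof}

\section{Local contributions and sign rules}

\subsection{Modules on one axis}\label{sec-one}
For $a\le4$, the group $G_a$ acts on the coordinates $(x_j)_{j\in[5]\setminus a}$ as it does on $\C^4$, with $x_5$ in place of $x_a$.

\begin{prp}\label{prp-one}
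Let $a\in[5]$, $b\in[4]\setminus a$ and $f=u_a-1$. The zeros of $s$ at which $x_a$ is invertible are isolated and reduced. They correspond to the solid partitions $\pi$ in the directions $j\ne a$ whose $G_a$-colouring induces $R$. At such a zero,
\[
\det(y-cu_a|V_0)\cdot\Pf(C)/\nu_b=\sw^b_\pi[c,y].
\]
The right side is taken for the group $G_a$, with parameters $\kappa_{aj}^{m_a}$ and square roots $p_{aj}^{m_a}$.
\end{prp}
\begin{proof}
Write $X=x_a$, $m=m_a$, $\theta_j=z_j^2$ and $\tilde t_j=\theta_j^m$.

\emph{Step 1: the zeros.} We have
\[
\mathcal A/\mathcal A(X^m-1)=\bigoplus_{\zeta^m=1}\mathcal A/\mathcal A(X-\zeta).
\]
The $\zeta$-th summand has a basis $x^\alpha$ of eigenvectors of $X$, with eigenvalues $\zeta\theta^\alpha$. Two of these eigenvalues agree only if the $\zeta$ agree and the $\alpha$ differ by a multiple of $(1,1,1,1)$. So each eigenspace is free of rank one over $\C[U]$, where $U=\prod_{j\ne a}x_j$. As $U$ is nilpotent on finite-dimensional quotients, these quotients are monomial.

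The group $G$ permutes the summands transitively, with stabilizer $G_a$. Hence $V=\bigoplus_\zeta W_\zeta$ and $v=\sum v_\zeta$, where $W_\zeta$ has basis $x^\alpha v_\zeta$, $\alpha\in\pi$, for a single solid partition $\pi$.

\emph{Step 2: the moving part.} Let $\Theta$ act on $H_S$ and $H_{S\cup a}$ by $\phi\mapsto\theta_SX^{-1}\phi X$. It fixes each $x_j$, and it preserves $\omega$ and the trace pairing. With $J_S\phi=z_S^{-1}X\phi$ we have $D_S=J_S(1-\Theta)$.

An element of $H_S$ is determined by its restriction to $W_1$. So $H_S$ has a basis of maps $x^\beta v_1\mapsto x^\alpha v_\zeta$, where $\rho(\alpha)-\rho(\beta)=\rho_S$ on $G_a$. The eigenvalue of $\Theta$ on such a map is $\zeta^{-1}\theta_S\theta^{\beta-\alpha}$. Similarly $V_0\cong W_1^{G_a}$, and $u_a$ acts on it with eigenvalues $\tilde t^\alpha$.

The spaces $H_S^f=\ker(1-\Theta)$ and $V_0^f=\ker(u_a-1|V_0)$ form a block and a subcomplex $C^f$. Lemma \ref{lem-model}(1),(2) applies to the quotient. Taking the product over $\zeta$, and using $\prod_{\zeta\ne1}(1-\zeta)=m$, we find
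\begin{equation}\label{eq-moving}
\frac{\Pf(C/C^f)}{\nu_{a,b}(J)}=m^{\dim V_0^f}\,
\frac{\prod'_{\rm adm.}\big(1-\tilde t_S\tilde t^{\beta-\alpha}\big)^{(-1)^{|S|}}}{\prod'_{\rho(\alpha)=0}(\tilde t^\alpha-1)}.
\end{equation}
Here colours refer to $G_a$, and the primes omit vanishing factors. We have also used $\sum_{S\subset B}(-1)^{|S|}h_S^f=\dim V_0^f$, which is Lemma \ref{lem-known}(1).

\emph{Step 3: the fixed part.} We claim that
\begin{equation}\label{eq-fixed}
\Pf(C^f)/\nu_{a,b}(J)=(-1)^{\mu_\pi}m^{-\dim V_0^f},
\end{equation}
where $\mu_\pi$ is taken with preferred direction $b$. Restriction to $W_1$ identifies $C^f$ with the corresponding complex for the trivial group, with two changes. First, the trace is multiplied by $m$, in $\omega$ and in the model alike. Second, the component of $d_1$ with values in $V_0^f$ is multiplied by $m$. So we may assume $G=1$ and $m=1$.

Let $K^0\xrightarrow{\partial_0}K^1\xrightarrow{\partial_1}K^2$ be the fixed part of the deformation complex of the four variables $x_j$, $j\ne a$, and of $v$:
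\[
K^0=H^f_\emptyset,\qquad K^1=\bigoplus_{j\ne a}H_j^f\oplus V_0^f,\qquad K^2=\bigoplus_{S\not\ni a,\,|S|=2}H_S^f .
\]
On $H_S^f$ we have $z_S^{-1}X\phi=z_S\phi X$. Hence $(\xi,\xi')=\sum_S\epsilon_S\tr(z_S^{-1}X\xi_S\xi'_{S'})$, summed over all six $S$, is a non-degenerate symmetric form on $K^2$.

Use $\phi\mapsto X\phi$ and $\phi_j\mapsto z_j^{-1}X\phi_j$ to identify $H_a^f$ with $K^0$, and $\bigoplus H_{aj}^f\oplus V_0^f$ with $K^1$. Using $Xx_j=z_j^2x_jX$ and $Xv=v$, the complex $C^f$ becomes
\begin{gather*}
K^0\to K^1\oplus K^0\to K^2\oplus K^1,\\
d_0g=(\partial_0g,0),\qquad d_1(\phi,g)=(\partial_1\phi,-\partial_0g),\qquad\omega=-(\partial_1\psi,\xi),
\end{gather*}
where $(\xi,\psi)$ are the coordinates on $K^2\oplus K^1$. To check the last formula, note that the terms of \eqref{eq-omega} containing $x_i$ and $\xi_{aj}=z_j^{-1}X\psi_j$ add up to
\[
-\epsilon(a,i,j,l,n)\tr\big(z_i^{-1}z_j^{-1}X(p_{ij}^{-1}x_i\psi_j-p_{ij}\psi_jx_i)\,\xi_{ln}\big).
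\]
In these coordinates the model has $d_0=1$, and $d_1=1$ except for a sign on $H_b^f$. Its form is $(\xi_\Lambda,\xi_{\Lambda^*})$, where $\Lambda=\bigoplus_{S\subset B}H_S^f$ and $\Lambda^*=\bigoplus_{S\ni b}H_S^f$ are the two halves of $K^2$.

Keep the spaces $K^i$ fixed and let $p$ vary over the whole torus. At $p=1$, the complex $K^\bullet$ computes the $\T$-fixed tangent space of $\Hilb(\C^4)$. By Lemma \ref{lem-known}(1), it is exact at $K^0$ and $K^1$ on a Zariski open set containing $p=1$, and hence at our very general $p$. So $C^f$ is a Pfaffian complex. The subspace $L=\im\partial_1$ is isotropic, because $\omega$ kills $\im d_1$. It has half the dimension of $K^2$, again by Lemma \ref{lem-known}(1).

Choose an isotropic complement $L^*$ and a splitting $K^1=K^0\oplus L$. Apply the rotation $(\phi,\phi')\mapsto(-\phi',\phi)$ to the two copies of $K^0$ in $C^1$, and to the two copies of $L$ in $C^2$. It has determinant $1$. It turns $C^f$ into the complex with $d_0=1$, $d_1=1$ and form $(\xi_L,\xi_{L^*})$. The volume forms on $K^2$ defined by $(\xi_L,\xi_{L^*})$ and $(\xi_\Lambda,\xi_{\Lambda^*})$ differ by $(-1)^{\dim L\cap\Lambda^*}$. Therefore
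\[
\Pf(C^f)/\nu_{a,b}(J)=(-1)^{h_b^f+\dim L\cap\Lambda^*},\qquad \dim L\cap\Lambda^*=\dim\operatorname{coker}(K^1\to\Lambda).
\]
The parity of the intersection of two maximal isotropic subspaces is constant in connected families, so we may compute it at $p=1$. There $K^1\to\Lambda$ has the same image as the middle differential of the Koszul complex computing $\Ext^\bullet(\mathcal O_\pi,\mathcal O_\pi)^\T$ over $\C[x_j:j\in B]$. By Lemma \ref{lem-known}(2), the cokernel has dimension $h_B^f-\mu_\pi=h_b^f-\mu_\pi$. This proves \eqref{eq-fixed}.

\emph{Step 4: conclusion.} We have
\begin{equation}\label{eq-nu}
\nu_{a,b}(J)/\nu_b=\prod_{\rm adm.}\big(\tilde t_S^{-1/2}\tilde t^{\alpha}\big)^{(-1)^{|S|}}.
\end{equation}
For $a=5$ this is Lemma \ref{lem-model}(1). For $a\le4$, compare $J$ with left multiplication by $X$, to which Lemma \ref{lem-model}(4) applies. This gives \eqref{eq-nu} without the factors $\tilde t^\alpha$, and those factors cancel between $S$ and $S\cup5$.

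By Lemma \ref{lem-mult}, $\Pf(C)/\nu_b$ is the product of \eqref{eq-moving}, \eqref{eq-fixed} and \eqref{eq-nu}. Now
\[
\tilde t_S^{-1/2}\tilde t^\alpha\big(1-\tilde t_S\tilde t^{\beta-\alpha}\big)=\tilde t^{(\alpha+\beta)/2}\,[\tilde t^{\alpha-\beta}/\tilde t_S],
\]
and $\tilde t_S^{-1/2}\tilde t^\alpha=\tilde t^{(\alpha+\beta)/2}$ for the omitted factors. By \eqref{eq-ell}, the product is $(-1)^{\mu_\pi}\ell_\pi[-\sv^b_\pi]\prod_{\rho(\alpha)=0}\tilde t^{-\alpha/2}$. Multiplying by $\prod_{\rho(\alpha)=0}(y-c\tilde t^\alpha)$ gives the result.
\end{proof}

The first part of the following corollary is an orbifold form of the symmetry proved in \cite{Mon}.

\begin{coro}\label{cor-sym}
\begin{enumerate}
\item For every $b\in[4]$, the weight $\sw^b_\pi$, evaluated at the square roots $(\tau_j)_{j\ne b}$, equals $\sw_\pi$.
\item If $\rho_a=0$, then $\sw_\pi$ involves no square root other than $\tau_a$.
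\item In Proposition \ref{prp-one}, $\det(y-cu_a|V_0)\Pf(C)/\nu$ equals $\sw_\pi[c,y]$ for the group $G_a$. It is evaluated at $t$ if $a=5$. It is evaluated at $1/t^{(a)}$, with square root $\tau_a^{-m_a}$, if $a\le4$.
\end{enumerate}
\end{coro}
\begin{proof}
Let $b\le3$. Proposition \ref{prp-one} for $a=5$ and Lemma \ref{lem-model}(3) give $\sw_\pi=(-1)^{\eta_b}\sw^b_\pi$, for square roots with product $1$. By \eqref{eq-parity} and $h_S=h_{[4]\setminus S}$, the parity of $\sw^b_\pi$ in $t_4^{1/2}$ is $\eta_b$. This proves (1).

For (2), take $b\ne a$ in \eqref{eq-parity}. For $j\ne a,b$ the exponent of $t_j^{1/2}$ is even, because $h_{S\cup a}=h_S$.

For $a\ne4$, part (3) is the proposition with $b=4$. For $a=4$ take $b=3$. The extra sign is $(-1)^{\eta_3}$, and $\eta_3$ is $m_4$ times the same number for $G_4$. So this sign replaces the square root $p_{45}^{m_4}$ by $(-p_{45})^{m_4}=\tau_4^{-m_4}$.
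\end{proof}

\subsection{Modules on two axes}
\begin{prp}\label{prp-two}
In Lemma \ref{lem-proper}, let $M=V^a$ and $N=V^{a'}$ with $1\le a<a'\le5$. The block $\Hom(M,N)\oplus\Hom(N,M)$, without framing terms, is a Pfaffian complex with
\[
\Pf/\nu=\tau_a^{\langle M,N\rangle_a}.
\]
If $a'\le4$, then $\langle M,N\rangle_a=0$.
\end{prp}
\begin{proof}
Take $b=4$ if $a\le3$, and $b=3$ if $a=4$. Since $x_a$ is invertible on $M$ and nilpotent on $N$, every $D_S$ is invertible on this block. The two terms of $D_S$ commute and one of them is nilpotent. So for $S\subset B\setminus5$,
\[
\det(D_S^{-1}D_{S\cup5})=p_{a5}^{\,h_S(M,N)-h_S(N,M)}.
\]
As $M$ is $\rho_a$-invariant, $h_{S\cup b}(M,N)=h_{(B\setminus5)\setminus S}(N,M)$. Hence
\[
\sum_{S\subset B\setminus5}(-1)^{|S|}\big(h_S(M,N)-h_S(N,M)\big)=\langle M,N\rangle_a .
\]
Apply Lemma \ref{lem-model}(2), and compare $D$ with $J_S=J_{S\cup5}=D_S$ using parts (1) and (4). This gives $\Pf/\nu_b=p_{5a}^{\langle M,N\rangle_a}$, which is the claim for $a\le3$.

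For $a=4$, the $\rho_4$-invariance of $M$ shows that on this block
\[
\eta_3=\sum_{S\subset\{1,2\}}\big(h_S(M,N)+h_S(N,M)\big)\equiv\langle M,N\rangle_4\pmod 2.
\]
So the sign of Lemma \ref{lem-model}(3) replaces $p_{54}$ by $\tau_4$.

Finally, if $a'\le4$, then the terms $S$ and $S\cup a'$ in $\langle M,N\rangle_a$ cancel, since $N$ is $\rho_{a'}$-invariant.
\end{proof}

The last argument also shows that the four actions \eqref{eq-action} commute with each other.

\section{$\DT_4$-invariants of $[\C^4/G]$}

\subsection{The five-term relation}
Let $\overline{\sZ}_a[c,y]$ be the series $\DT_{G_a}[c,y]$, evaluated at $1/t^{(a)}$ with square root $\tau_a^{-m_a}$.

\begin{thm}\label{thm-five}
The coefficient of $q^R$ in
\begin{equation}\label{eq-main}
\overline\sZ_1[c_1,y]\circ_1\overline\sZ_2[c_2,y]\circ_2\overline\sZ_3[c_3,y]\circ_3\overline\sZ_4[c_4,y]\circ_4\DT_G[c_5,y]
\end{equation}
is a polynomial in $y$ of degree at most $\frac12\chi(R,R)$. In particular it is zero if $\chi(R,R)<0$.
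\end{thm}
\begin{proof}
Put all $e_i=1$, and trivialize the determinant by $\nu$. By Lemmas \ref{lem-res} and \ref{lem-proper}(1),
\[
I_R(w,c,y)=\operatorname{Res}\Big(\det\big(y-\textstyle\sum_ic_iu_i\,\big|\,V_0\big)\,\omega^k/k!\Big)
\]
is a polynomial in $(w,c,y)$. We fix its sign so that a reduced zero contributes the determinant times $\Pf(C)/\nu$. We will show that $I_R(1,c,y)$ is the coefficient of $q^R$ in \eqref{eq-main}.

Fix $a$, and consider the part of the zero scheme where $x_a$ is invertible. Take $e_a=w=1$ and let the other $e_j$ vary. If this part is non-empty and $a\le4$, then $R$ is $\rho_a$-invariant, so $\chi(R,R)=0$. The family is proper over $\mathbb A^4$ by Lemma \ref{lem-proper}(2). Its fibre over $0$ is finite and reduced by Proposition \ref{prp-one}.

The set of parameters where the fibre is not finite and reduced is closed. It is also invariant under the scalings of Lemma \ref{lem-scale}, and it avoids $0$. So it is empty. On these modules the determinant equals $\det(y-c_au_a|V_0)$, because the other $x_j$ generate a nilpotent ideal. By Lemma \ref{lem-scale}, the residue of this family is a scale-invariant polynomial in $(e_j)_{j\neq a}$, hence a constant. By Corollary \ref{cor-sym}(3), summing it over $R$ gives $\Ind_a\overline\sZ_a[c_a,y]$ if $a\le4$, and $\DT_G[c_5,y]$ if $a=5$.

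Now let $w=1$ and all $e_i=1$. By Lemma \ref{lem-proper}, a zero of $s$ is a direct sum of five framed modules $V^a$ of the kind just considered. Conversely, every such sum is cyclic, as the summands have no common simple quotient. The complexes of the five summands, with their framing terms, form a subcomplex of $C$. The quotient is the sum of the blocks of Proposition \ref{prp-two}, and $\omega$ is block diagonal. By Lemma \ref{lem-mult} the zero is reduced, and its contribution is the product of the five separate contributions and of $\prod_{a\le4}\tau_a^{\langle V^a,V^5\rangle_a}$. Summing over all zeros gives the coefficient of $q^R$ in \eqref{eq-main}.

Finally, scale each $x_i$ by $\lambda^{1/m_i}$, and scale $w$ and $y$ by $\lambda$. This multiplies $f$ by $\lambda$ and the determinant by $\lambda^{R_0}$. By Lemma \ref{lem-scale},
\[
I_R(\lambda,c,\lambda y)=\lambda^{\chi(R,R)/2}I_R(1,c,y).
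\]
So the polynomial $I_R$ is homogeneous of degree $\frac12\chi(R,R)$ in $(w,y)$. This proves the theorem for very general $p$, and hence as an identity of rational functions.
\end{proof}

For $G=1$ and all $c_i=1$, the product \eqref{eq-main} is independent of $y$ and equals $1$ at $y=1$. This is \eqref{eq-five}.

\subsection{Groups fixing an axis}
Suppose that $\rho_a=0$. Then $G_a=G$, the form $\chi$ vanishes, and $\circ_a$ is the quantum torus product $*$ with parameter $\tau_a$.

\begin{prp}\label{prp-cocycle}
If $\rho_a=0$, then
\begin{equation}\label{eq-cocycle}
\DT_G[c',y]=\DT_G[c,y]*\DT_G[c',c].
\end{equation}
Consequently:
\begin{enumerate}
\item the $*$-inverse of $\DT_G$ is obtained from $\DT_G$ by inverting all $\tau_i$;
\item $\DT_G=\sA(yq_0)^{-1}*\sA$, where $\sA=\DT_G[1,0]$;
\item $\sA$ is the unique series in $1+(q_0)$ with $\sA=\sA(t_aq_0)*\DT_G|_{y=t_a}$.
\end{enumerate}
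\end{prp}
\begin{proof}
For $b\ne a$ the form $\langle-,-\rangle_b$ vanishes, and $\langle M,-\rangle_a=0$ whenever $M$ is $\rho_b$-invariant. So all four operators in \eqref{eq-main} are left $*$-multiplications.

Put $c_1=\dots=c_4=c$ and $c_5=c'$. Then \eqref{eq-main} has the form $\mathsf B[c,y]*\DT_G[c',y]$, with $\mathsf B[c,c]=1$. It is independent of $y$ by Theorem \ref{thm-five}. Setting $y=c$ shows that it equals $\DT_G[c',c]$. Taking $c'=c$ gives $\mathsf B[c,y]=\DT_G[c,y]^{-1}$, and \eqref{eq-cocycle} follows.

Taking $c'=y$ in \eqref{eq-cocycle} shows that $\DT_G[c,y]^{-1}=\DT_G[y,c]$. Here $\ell_\pi=1$ and $\sv_\pi$ has rank $R_0$, so inverting the $\tau_i$ interchanges $c$ and $y$ in $\sw_\pi[c,y]$. This gives (1).

Part (2) is \eqref{eq-cocycle} with $(c',c,y)$ replaced by $(1,y,0)$. In (3), the equation is (2) at $y=t_a$. It determines $(1-t_a^{R_0})\sA_R$ from coefficients of lower degree.
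\end{proof}

\subsection{Proofs of the main theorems}\label{sec-proofs}

\begin{proof}[Proof of Theorem \ref{thmA}]
We have $\langle\Ind_aR',\Ind_aR''\rangle_a=m_a\langle R',R''\rangle_a$. So \eqref{eq-action} is an action of the quantum torus of $G_a$ with parameter $\tau_a^{m_a}$. By Proposition \ref{prp-cocycle}(1), $\sZ_a$ is the inverse of $\overline\sZ_a[1,y]$ in that algebra.

Let $\mathsf P$ be the series \eqref{eq-main} with all $c_i=1$. Then $\DT_G=\sZ_1\circ_1\sZ_2\circ_2\sZ_3\circ_3\sZ_4\circ_4\mathsf P$. At $y=1$ we have $\mathsf P=1$. So for $R\ne0$ the polynomial $\mathsf P_R$ vanishes at $y=1$, and by Theorem \ref{thm-five} it is zero unless $\chi(R,R)>0$.

The operators shift classes by elements of the radical of $\chi$, so they preserve $\chi(R,R)$. The formula for $\DT_G^{\le0}$ follows, using the last assertion of Proposition \ref{prp-two}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
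First let $G'$ be a group with $\rho_4=0$, and put $y=t_4$. Solid partitions containing $(0,0,0,1)$ then have weight zero. For a plane partition $\lambda$, the symmetric obstruction theory of $\Hilb(\C^3)$ gives
\[
\sv_\lambda-t_4\overline{Z_\lambda}^{\,G'}=T_\lambda-t_4\overline{T_\lambda}.
\]
No weight of $T_\lambda$ is a power of $t_4$, by \cite[Lem.~4.1]{BF}. Therefore
\[
\DT_{G'}|_{y=t_4}=\sum_\lambda(-\tau_4)^{R(\lambda)_0}\,q^{R(\lambda)}\prod_{x\in T_\lambda}\frac{[t_4/x]}{[x]},
\]
where $x$ runs over the weights of $T_\lambda$.

Multiply $t_i$ by $\varsigma^{\sigma_i}$ for $i\le3$, and let $\varsigma\to+\infty$. The ratio $[t_4/x]/[x]$ tends to $\tau_4$ if $x\to0$, and to $\tau_4^{-1}$ if $x\to\infty$. So the series tends to $\mathsf D$. By Proposition \ref{prp-cocycle}(2),(3), each coefficient of $\DT_{G'}$ is a polynomial over $\mathbb Q(\tau_4)[y]$ in the coefficients of this series. Hence $\DT_{G'}$ tends to $\mathsf E_{G'}^\sigma(\tau_4,y)$. By Corollary \ref{cor-sym}(1), the same holds with any axis in place of the fourth.

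Now replace $\kappa_{ab}$ by $\varsigma^{\sigma_{ab}}\kappa_{ab}$ in Theorem \ref{thmA}. This does not change the $t_a$, so it does not change $\DT_G^{\le0}$. As $\varsigma\to+\infty$, the factor $\sZ_a$ tends to $\mathsf E_{G_a}^{\sigma^{(a)}}(\tau_a^{m_a},y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
Let $G'=\Z_r$ act with characters $(1,-1,0,0)$, and define $\Phi$ and $Q$ for $G'$ as in the introduction. We claim that
\begin{equation}\label{eq-Zr}
\DT_{G'}|_{q_0\to-q_0}=\Exp\Big(\big(\varphi(t_1^r)+\varphi(t_2^r)+(\varphi(t_3)+\varphi(t_4))\Phi\big)\sum_{n\ge1}(1-y^n)Q^n\Big).
\end{equation}
At $y=t_4$ the left side is the K-theoretic $\DT_3$-series of $[\C^3/\Z_r]$, with $q_0$ rescaled by $-t_4^{1/2}$. There \eqref{eq-Zr} is Okounkov's theorem \cite[Thm.~3.3.6]{Oko} for $r=1$, and Thimm's theorem \cite[Thm.~5.1]{Thi} in general. To translate their notation, use the formula for $\sum\varphi(t_a)$ in the introduction and
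\[
\varphi(t_3)+\varphi(t_4)=\frac{[t_1t_2]}{[t_3][t_4]},\qquad
\frac{[y]}{[y^{1/2}Q][y^{1/2}Q^{-1}]}\bigg|_{Q\to y^{1/2}Q}=\sum_{n\ge1}(1-y^n)Q^n .
\]
The quantum torus of $G'$ is commutative, and the right side of \eqref{eq-Zr} has the form $\sA/\sA(yq_0)$. So Proposition \ref{prp-cocycle}(2),(3) proves \eqref{eq-Zr} for all $y$.

Substitute \eqref{eq-Zr} into Theorem \ref{thmA}. The exponent is the one asserted, plus a linear combination of terms $\varphi(\kappa_{ab}^n)$ with coefficients independent of $\kappa$. This extra part depends only on $t$, because $\DT_G^{\le0}$ does. Since $\varphi(0)=-\varphi(\infty)$, it has opposite limits along $(\sigma_{ab})$ and $(-\sigma_{ab})$. It is therefore zero.

Finally, let $G$ act freely off the origin, and let $\widetilde X$ be a toric crepant resolution. Its vertex series is the product of $\DT_1$ over the fixed points, with counting variable $Q$. In the exponent, the two ends of a compact invariant curve cancel, since $\varphi(1/t)=-\varphi(t)$. The only non-compact invariant curves are the strict transforms of the four axes, and these contribute $\varphi(t_a^{|G|})$.
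\end{proof}

\begin{exa}
The following case exhibits the sign of $\tau_4$, the twist $\ell_\pi$ and the action \eqref{eq-action}. Let $G=\Z_6$ act with characters $(1,1,1,3)$. Consider the classes $M=(1,0,0,1,0,0)$, which is induced from $G_4=\Z_3$, and $N=(1,3,0,0,0,0)$. Each of $M$, $N$ and $M+N$ contains exactly one solid partition. Writing $\ell$ for the twist in class $N$, Definition \ref{def-DT} gives
\[
\sw_M=\frac{t_4(y-1)}{1-t_4^2},\qquad \sw_N=\ell\,(y-1),\qquad
\sw_{M+N}=\tau_4^{-9}\,\ell\,\frac{t_4(y-1)(y-t_4^2)}{1-t_4^2}.
\]
Here $\langle M,N\rangle_4=-9$ and $\chi(M+N,M+N)=2$. The difference $\mathsf P_{M+N}=\sw_{M+N}-\tau_4^{-9}\sw_M\sw_N$ has degree one in $y$, as Theorem \ref{thmA} requires.
\end{exa}

\end{document}
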